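# Good reduction and heights of Kobayashi geodesics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a curve uniformized by a Fuchsian lattice with a modular embedding, for instance any Teichmüller curve, has potentially good reduction at all primes beyond an explicit bound that is linear in its area. The bound is sharp. Away from the discriminant of the trace field, it also controls the ramification of the field of moduli. This extends Beckmann's theorem on Belyi curves to lattices that need be neither arithmetic nor related to triangle groups, and gives an explicit set $S$ in Bogo's theorem on $S$-integral solutions of Picard–Fuchs equations. We also bound the degeneration of affine geodesics at the remaining primes. In genus zero, this shows that the height of the cusps is polynomial in the area.

&nbsp;

The four singular points of Apéry's differential equation for $\zeta(2)$ collide only modulo $5$. In Zagier's six sporadic equations with an integral solution [Za], they collide only modulo $2$, $3$ or $5$. These equations uniformize quotients of the upper half-plane $\mathbb H$ by subgroups of $\mathrm{PSL}_2(\mathbb Z)$, and for such curves the smallness of the bad primes is understood. By Beckmann's theorem [Be], a subgroup of index $n$ defines a curve with potentially good reduction and unramified field of moduli at every prime $p>n$. Javanpeykar [Ja] later bounded the height of this curve by a polynomial in $n$. Both proofs use the Belyi map to the $j$-line.

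Bouw and Möller [BM] found that integral solutions also arise from non-arithmetic groups with a modular embedding, that is, from *Kobayashi geodesics* [MV]. Bogo [Bo] proved that the Picard–Fuchs equations of every affine Kobayashi geodesic of genus zero have solutions that are integral outside a finite set $S$ of primes. His set comes from spreading out the family, and he leaves its determination open [Bo, §1.3]. Individual Teichmüller curves have been treated by computing their equations [BM, KM], and Kumar and Mukamel observed that their examples are singular only at small primes. To our knowledge there has been no general explanation, since these curves come with no Belyi map of controlled degree.

We show that the modular embedding can take the place of the Belyi map. Let $Y=\mathbb H/\Gamma$, where $\Gamma$ is a lattice with a modular embedding over a totally real field $F$ of degree $g$ (Section 1.1). The lattice may be cocompact and may have torsion. Let $\chi(Y)$ be the orbifold Euler characteristic, and put
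$$
w=\operatorname{lcm}\{a\ge 1: 2\cos(2\pi/a)\in F\},\qquad n=-\frac w2\,\chi(Y).
$$
For a subgroup of $\mathrm{PSL}_2(\mathbb Z)$ we have $w=12$, and $n$ is the index. Let $e_p$ be the largest ramification index of $p$ in $F$.

**Theorem** (Theorems 1 and 2). *Suppose that $p\nmid w$ and $p>e_p(n+1)$. Then $Y$ has potentially good reduction at every place above $p$, and its cusps and elliptic points remain distinct there. If $p$ is unramified in $F$, it is also unramified in the field of moduli of $Y$.*

When $w=12$ and $p\geq5$ is unramified, the condition is $p>6|\chi(Y)|+1$, whatever the degree of $F$. Infinitely many Shimura curves have bad reduction at $p=n+1$, and the factor $e_p$ cannot be dropped (Example 1).

**Corollary** (Corollary 1). *For an affine Kobayashi geodesic of genus zero, the normalized holomorphic solutions of the Picard–Fuchs equations are integral outside*
$$
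S=\{p: p\le n+1\}\cup\{p: p\mid w\cdot\operatorname{disc}F\}.
$$
*Their coefficients generate a number field unramified outside $S$.*

At the remaining primes we bound the thickness of the nodes of the stable reduction. This gives an analogue of Javanpeykar's theorem.

**Theorem** (Theorem 3). *If $Y$ has genus zero, the cross-ratio of any four cusps has logarithmic Weil height at most $c\,n^{g+5}$, where $c$ depends only on $F$.*

We assume a modular embedding throughout. Zagier's conjecture, which would deduce modularity from integrality alone, is not proved here.

The proof of the first theorem starts from the fact that a Kobayashi geodesic carries a Hodge line bundle attaining equality in the Arakelov inequality [VZ, MV]. If the inequality held on each component of a semistable reduction, adding up would leave no room for nodes. In characteristic $p$ it fails, because of Frobenius pull-backs and of Moret-Bailly's families [MB], whose Hodge bundle is not nef. We show that a failure requires a degree of about $p$, in units where the geodesic has degree $n$. The main step is Proposition 1.

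Several ingredients are borrowed. The comparison of Hodge bundles through Frobenius is familiar from the Goren–Oort stratification [TX], and Lemma 1 is a purity argument in the manner of de Jong and Oort [dJO]. The passage from Hilbert modular $q$-expansions to integral solutions follows Möller and Zagier [MZ]. Section 3 uses slope estimates on dual graphs as in [KRZ].

## 1. Good reduction of Kobayashi geodesics

### 1.1. Modular embeddings and abelian schemes

Let $\sigma_1,\dots,\sigma_g$ be the real embeddings of $F$. Let $B$ be a quaternion algebra over $F$ whose split real places are $\sigma_1,\dots,\sigma_r$, with $r\geq1$, and choose isomorphisms $\rho_j\colon B\otimes_{\sigma_j}\mathbb R\to M_2(\mathbb R)$ for $j\le r$. A *lattice with a modular embedding over $F$* is a group $\Gamma\ni-1$ of norm one units in an order of $B$ with the following two properties. The group $\rho_1(\Gamma)$ is a lattice in $\mathrm{SL}_2(\mathbb R)$, and there are holomorphic maps $\varphi_1=\mathrm{id},\varphi_2,\dots,\varphi_r\colon\mathbb H\to\mathbb H$ with
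$$
\varphi_j(\rho_1(\gamma)z)=\rho_j(\gamma)\varphi_j(z),\qquad\gamma\in\Gamma .
$$
Examples are the norm one groups of Shimura curves, triangle groups [CW], and the Veech groups of Teichmüller curves [Mc, Mö]. If $\Gamma$ has cusps, then $B=M_2(F)$ and we are in the setting of [Bo].

We call the cusps and elliptic points of $\overline Y$ its *special points*. An elliptic point of order $a$ gives $2\cos(\pi/a)\in F$, so $2a\mid w$. Hence $n$ is a positive integer. We call a prime $p$ *large* if $p\nmid w$ and $p>e_p(n+1)$.

Fix any prime $p$. We recall Shimura's construction of a family of abelian varieties. If $B=M_2(F)$, put $M=F$ and $V=F^2$. Otherwise choose a totally imaginary quadratic extension $M\subset B$ of $F$, unramified over $F$ above $p$, and put $V=B$, with $\Gamma$ acting on the left and $M$ on the right. In both cases $\dim_MV=2$. The group $\Gamma$ acts with determinant one and preserves an $\mathcal O_M$-lattice $\Lambda$.

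A point $z\in\mathbb H$ defines a complex structure on each $V\otimes_{F,\sigma_j}\mathbb R$. For $j\le r$ take the square root of $-1$ in $\mathrm{SL}_2(\mathbb R)$ fixing $\varphi_j(z)$, with the sign that makes the Hodge filtration holomorphic. For $j>r$ take a fixed square root of $-1$ in $M\otimes_{F,\sigma_j}\mathbb R$. A polarization is given by $\operatorname{Tr}_{F/\mathbb Q}(\xi\det(x,y))$ for a suitable $\xi\in F$, respectively by $\operatorname{Tr}_{F/\mathbb Q}\operatorname{trd}(x\xi\bar y)$ for a suitable totally imaginary $\xi\in M$.

Choose an odd prime $\ell\ne p$. Let $\Gamma(\ell)$ be the kernel of the action on $\Lambda/\ell\Lambda$, and put
$$
U=\mathbb H/\Gamma(\ell)=X\smallsetminus D,\qquad G=\Gamma/\Gamma(\ell),\qquad m=|G|/2,
$$
where $X$ is projective and $D$ is the set of cusps. We obtain an abelian scheme $A\to U$ of relative dimension $[M:\mathbb Q]$, with commuting actions of $\mathcal O_M$ and $G$, and with $A[\ell]=\Lambda/\ell\Lambda$. The group $G/\{\pm1\}$ acts faithfully on $X$ with quotient $\overline Y$. Writing $g_X$ for the genus, we have
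$$
\kappa:=2g_X-2+|D|=2mn/w .
$$

The canonical extension of $H^1_{dR}(A/U)$ splits into eigenbundles $H_\sigma$ of rank two and degree zero, indexed by the embeddings $\sigma\colon M\to\mathbb C$. Their Hodge subbundles satisfy
$$
\deg\omega_\sigma\le\kappa/2. \tag{1}
$$
Indeed, either $\omega_\sigma$ is horizontal and has degree zero, or it is a line bundle with non-zero Kodaira–Spencer map $\omega_\sigma\to(H_\sigma/\omega_\sigma)\otimes\Omega^1_X(D)$. The same bound holds for the dual scheme $A^\vee$.

Fix an extension of $\sigma_1$ to $M$, again written $\sigma_1$. Its period map is the identity, so its Kodaira–Spencer map is an isomorphism and
$$
\deg\omega_{\sigma_1}=\kappa/2. \tag{2}
$$

Conversely, if the Kodaira–Spencer map of an eigenbundle is an isomorphism, so is its period map [VZ; MV, Theorem 1.2]. Every $\operatorname{Aut}(\mathbb C)$-conjugate of $U$ is therefore uniformized by the monodromy of an eigenbundle of the conjugate family. These groups have algebraic traces, so there are only countably many conjugates. Hence $U$ and $Y$ are defined over $\overline{\mathbb Q}$.

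We fix an arbitrary isomorphism $\mathbb C\simeq\overline{\mathbb Q}_p$. Put $k=\overline{\mathbb F}_p$ and $W=W(k)$. We regard all the above objects as defined over a finite Galois extension $K$ of $W[1/p]$, which we enlarge when necessary. Let $R$ be its ring of integers and $\pi$ a uniformizer.

### 1.2. Families in characteristic $p$

Let $C$ be a smooth projective curve over $k$. Let $\mathcal A\to C$ be a generically abelian semi-abelian scheme of relative dimension $[M:\mathbb Q]$ with an action of $\mathcal O_M$, and let $\mathcal A^\vee$ be the semi-abelian extension of its dual. The character group of the toric part of a fibre is an $\mathcal O_M$-module, so each fibre is an abelian variety or a torus. Let $\Sigma_C$ be the set of points with toric fibre.

Put $\omega=(\operatorname{Lie}\mathcal A)^*$ and $\mathfrak t=\operatorname{Lie}\mathcal A^\vee$. The first de Rham cohomology extends functorially to a vector bundle $H$ on $C$ with:

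* an exact sequence $0\to\omega\to H\to\mathfrak t\to0$;
* a connection $\nabla\colon H\to H\otimes\Omega^1_C(\Sigma_C)$ with nilpotent residues;
* an injection $\mathrm{Fr}^*\mathfrak t\to H$, where $\mathrm{Fr}$ is the absolute Frobenius of $C$.

Outside $\Sigma_C$ these are the Hodge filtration, the Gauss–Manin connection and the conjugate filtration [K1, §2]. At a point of $\Sigma_C$, use the uniformization $T/P$ by a torus [FC, Ch. III]. The lattice $H$ is spanned by $\operatorname{Hom}(P,\mathbb Z)$ and the forms $d\chi/\chi$, for characters $\chi$ of $T$. The classes of the first kind are horizontal, are fixed by Frobenius and generate $\mathfrak t$. The connection sends $d\chi/\chi$ to the homomorphism $u\mapsto d\log\chi(u)$ on $P$. This gives the three properties at that point.

All these bundles split into generalized eigenspaces indexed by the homomorphisms $\tau\colon\mathcal O_M\to k$. The Frobenius map sends $\mathrm{Fr}^*\mathfrak t_\tau$ into $H_{\tau^p}$.

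For a vector bundle $E$ on $C$, let $\deg^+E\ge0$ be the largest degree of a subsheaf. It is the degree of the positive-slope part of the Harder–Narasimhan filtration. The function $\deg^+$ is monotone under injections and subadditive in exact sequences, and
$$
\deg^+E=\deg E+\deg^+E^*,\qquad \deg^+\mathrm{Fr}^*E\ge p\deg^+E. \tag{3}
$$

### 1.3. Semistable models

Let $\mathcal X_0$ be the stable model of the pointed curve $(X,D)$. We also call the closures of the points of $D$ in a model *cusps*.

There is a regular semistable $G$-equivariant model $\mathcal X\to\mathcal X_0$, dominating any prescribed model, over which $A$ and $A^\vee$ extend to semi-abelian schemes $\mathcal A$ and $\mathcal A^\vee$. To construct it, note that $(A\times A^\vee)^4$ is principally polarized by Zarhin's trick. It therefore defines a map from $X$ to a projective toroidal compactification of a Siegel moduli scheme of level $\ell$, which carries a semi-abelian scheme [FC, Ch. IV–V]. Take an equivariant model on which this map and its $G$-translates are defined. After extending $K$, there is a unique minimal semistable model dominating it [Li, §2]. Let $\mathcal X$ be the minimal desingularization of that model.

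Over a normal base, homomorphisms of semi-abelian schemes extend from dense open sets [FC, I.2.7]. Hence the projectors onto $A$ and $A^\vee$ extend, as do the actions of $\mathcal O_M$ and $G$.

By a *component* we mean the normalization of an irreducible component of $\mathcal X_k$. We call it *abelian* or *toric* according to the generic fibre of $\mathcal A$ on it. The locus of toric fibres is the preimage of the boundary divisor, so it is the union of the cusps and the toric components. On a toric component, $\mathcal A$ and $\mathcal A^\vee$ are tori. Their Lie algebras become trivial on a finite étale cover, so $\deg^+$ vanishes on all their direct summands and on the duals of these.

**Lemma 1.** *Let $\mathcal X'$ be a semistable model dominated by $\mathcal X$, and let $x\in\mathcal X'(k)$.*

1. *If $x$ lies on no cusp and the components through $x$ are abelian, then all fibres of $\mathcal A$ above $x$ are abelian.*
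2. *Suppose that $x$ is a smooth point. If it lies on a toric component and on no cusp, or on an abelian component and on exactly one cusp, then all fibres above $x$ are tori.*

*Proof.* It suffices to determine the type of the components above $x$. By the Néron–Ogg–Shafarevich criterion, a component is toric exactly when its inertia group has infinite image on $T_\ell A$. Let $O$ be the henselian local ring of $\mathcal X'$ at $x$.

In the first case, $T_\ell A$ is a local system on the punctured spectrum of $O$. The fundamental group of this scheme is finite. For regular $O$ it is trivial by purity, and the singularity $uv=\pi^a$ is finitely covered by the regular scheme $u'v'=\pi$. So no component above $x$ is toric.

In the second case, the toric component or the cusp is a regular divisor $z=0$ in $\operatorname{Spec}O$. The monodromy on its complement is pro-$\ell$, since $A[\ell]$ is constant. By Abhyankar's lemma it factors through the tower of $\ell$-power roots of $z$. It is infinite because the reduction along $z=0$ is toric. Since $z$ vanishes on every component above $x$, the inertia of each such component has infinite image. ∎

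### 1.4. Degrees on the special fibre

In this subsection we assume $p\nmid w$. The prime $p$ may still divide $|G|$.

**Lemma 2.** *If $\gamma\in G$ fixes $x\in\mathcal X(k)$, then $\gamma$ has order prime to $p$, and $\gamma^w$ acts trivially on $\mathcal A_x$ and $\mathcal A^\vee_x$.*

*Proof.* Suppose that $\mathcal A_x$ is abelian. The induced automorphism $\alpha$ has the same order as $\gamma$, since $G$ acts faithfully on $\Lambda/\ell\Lambda$. The module $T_\ell\mathcal A_x$ is free of rank two over $\mathcal O_M\otimes\mathbb Z_\ell$. The determinant of $\alpha$ on it has finite order and is $1$ modulo $\ell$, so it equals $1$.

By the Cayley–Hamilton theorem, $\alpha+\alpha^{-1}$ acts as an element of $M\otimes\mathbb Q_\ell$. Since $\operatorname{End}(\mathcal A_x)\otimes\mathbb Z_\ell$ acts faithfully, this element lies in $M$. It has the form $\zeta+\zeta^{-1}$, where $\zeta$ is a root of unity of the same order as $\alpha$. It is thus totally real and lies in $F$. Hence $\alpha^w=1$.

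If $\mathcal A_x$ is a torus, $\gamma$ acts on its character group by a root of unity in $M$, whose order divides $w$. The same holds for $\mathcal A_x^\vee$. Thus $\gamma^w$ fixes the free rank one submodule $\mathcal A_x[\ell]$ of $\Lambda/\ell\Lambda$. Having determinant one, it is unipotent, and its order divides $\ell$. ∎

For a component $C$, let $G_C$ be its stabilizer and put $o_C=[G:G_C]$.

**Lemma 3.** *Let $C$ be an abelian component, and let $E$ be a $G_C$-stable subbundle of $H$ or of $\mathfrak t$ on $C$. Then $(w\,o_C/m)\deg E$ is an integer. If $E\subset H$ is horizontal, this integer is divisible by $p$. The same holds with $A^\vee$ in place of $A$.*

*Proof.* An element acting trivially on $C$ acts trivially on the $\pi$-adic graded ring of the local ring of $\mathcal X$ at $C$. Its order is prime to $p$, so it acts trivially on $X$. The quotient map $\psi\colon C\to C/G_C$ is therefore Galois of degree $m/o_C$. It is tame by Lemma 2.

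By the same lemma, stabilizers act trivially on the fibres of $(\det E)^{\otimes w}$. This bundle thus descends to a line bundle $E_0$ on $C/G_C$, whose degree is $(w\,o_C/m)\deg E$.

Suppose that $E$ is horizontal. Then $\psi^*E_0$ has an invariant connection with zero residues. For a rational section $s$ of $E_0$, write $\nabla\psi^*s=\psi^*\eta\otimes\psi^*s$, with $\eta$ a rational differential on $C/G_C$. The ramification indices of $\psi$ are prime to $p$, so $\operatorname{res}_y\eta=\operatorname{ord}_ys$ in $k$ at every point $y$. The residue theorem gives $\deg E_0=0$ in $k$. ∎

**Proposition 1.** *Let $p$ be large and let $C$ be an abelian component. For every $\tau$, each horizontal $G_C$-stable subbundle of $H_\tau$ on $C$ has degree at most zero.*

*Proof.* Put $e=e_p$. For a pair $i=(\mathcal B,\tau)$ with $\mathcal B\in\{\mathcal A,\mathcal A^\vee\}$, consider the vector bundles
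$$
\omega_i=(\operatorname{Lie}\mathcal B)_\tau^*,\qquad\mathfrak t_i=(\operatorname{Lie}\mathcal B^\vee)_\tau
$$
on $\mathcal X$. Put $\bar\imath=(\mathcal B^\vee,\tau)$ and $i'=(\mathcal B,\tau^p)$, so that $\omega_i^*=\mathfrak t_{\bar\imath}$. At most $e$ embeddings of $M$ reduce to $\tau$. Since $\mathcal X_k$ is reduced, (1) gives
$$
\frac wm\sum_C\deg\omega_i|_C\le en. \tag{4}
$$
We first show that the numbers
$$
b_i=\frac wm\sum_C\deg^+\mathfrak t_i|_C
$$
all vanish. By Lemma 3, each $G$-orbit of components contributes a non-negative integer to $b_i$.

On every component we have
$$
p\deg^+\mathfrak t_i\le\deg^+\omega_{i'}+\deg^+\mathfrak t_{i'}. \tag{5}
$$
On abelian components this follows from Section 1.2, and on toric components both sides vanish. Summing (5) and using (3) and (4), we obtain
$$
p\,b_i\le en+b_{\overline{i'}}+b_{i'}. \tag{6}
$$
Suppose that $b=\max b_i\ge1$. Then $(p-2)b\le en$. Since $p>e(n+1)$, this forces $e=1$, $p=n+2$ and $b=1$.

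In this remaining case, (6) is an equality whenever $b_i=1$. Hence $b_{i'}=b_{\overline{i'}}=1$, and (5) is an equality on every component. The bundles $\mathfrak t_{i'}$ and $\omega_{i'}$ are then non-zero with ranks adding up to two, so they are line bundles. Replacing $i$ by $i'$, we may assume that $\mathfrak t_i$ is a line bundle.

Choose $C$ with $d=\deg^+\mathfrak t_{i'}|_C>0$. Equality in (5) shows that $\deg\mathfrak t_i|_C>0$. The orbit of $C$ then accounts for all of $b_i=b_{i'}=1$. Thus $\deg\mathfrak t_i|_C=d$ and $\deg^+\omega_{i'}|_C=(p-1)d$. But the line bundle $\mathrm{Fr}^*\mathfrak t_i$ has degree $pd$ and injects into $\omega_{i'}$ or into $\mathfrak t_{i'}$. This is a contradiction, so all $b_i$ vanish.

By (3), it follows that $\deg\omega_\tau=\deg^+\omega_\tau\ge0$ on every component. On abelian components we also get $\deg^+H_\tau\le\deg\omega_\tau$. For a subbundle $E$ as in the statement, (4) now gives
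$$
\frac{w\,o_C}{m}\deg E\le en<p .
$$
The left side is a multiple of $p$ by Lemma 3, so it is at most zero. ∎

### 1.5. The Arakelov inequality and good reduction

Let $\tau_1$ be the reduction of $\sigma_1$, and let $\mathcal L\subset\omega_{\tau_1}$ be the saturated subsheaf on $\mathcal X$ with generic fibre $\omega_{\sigma_1}$. It is reflexive of rank one on a regular scheme, hence invertible. Its restriction to each component injects into $\omega_{\tau_1}$.

**Proposition 2.** *Let $p$ be large. If $\deg\mathcal L|_C>0$, then $C$ is abelian and*
$$
2\deg\mathcal L|_C\le 2g_C-2+|\Sigma_C|.
$$

*Proof.* On a toric component $\deg^+\omega_{\tau_1}=0$, so $C$ is abelian. Consider $H^1_{dR}(\mathcal A)$ over the local ring of $\mathcal X$ at the generic point of $C$. The submodule on which $\mathcal O_M$ acts through $\sigma_1$ is saturated of rank two. It is horizontal and $G_C$-stable, and it contains $\mathcal L$. Its reduction extends to a horizontal $G_C$-stable subbundle $E\subset H_{\tau_1}$ on $C$. Let $L\subset E$ be the saturation of $\mathcal L|_C$.

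Proposition 1 shows that $\deg E\le0$. It also shows that $L$ is not horizontal, because $\deg L>0$. The Kodaira–Spencer map
$$
L\to(E/L)\otimes\Omega^1_C(\Sigma_C) \tag{7}
$$
is therefore non-zero. Comparing degrees proves the inequality. ∎

**Theorem 1.** *Let $p$ be large. Then $\mathcal X_0$ is smooth over $R$, and $A$ extends to an abelian scheme over the complement of the cusps. The quotient $\mathcal X_0/G$ is a smooth model of $\overline Y$ in which the special points are pairwise disjoint.*

*Proof.* For a component $C$ of $\mathcal X_0$, let $m_C$ be the number of its points that lie on cusps or over nodes of $\mathcal X_0$. The numbers $2g_C-2+m_C$ are positive and add up to $\kappa$. If $C$ is abelian, Lemma 1(1) gives $|\Sigma_C|\le m_C$.

The other components of $\mathcal X$ are rational. The model $\mathcal X$ is obtained from the minimal desingularization of $\mathcal X_0$ by blowing up points, and these are smooth points because $\mathcal X_k$ is reduced. In the model where such a component $C$ first appears, it carries at most two nodes and cusps in total. If $C$ is abelian, Lemma 1(1) applied to that model gives $|\Sigma_C|\le2$. So Proposition 2 gives $\deg\mathcal L|_C\le0$ for all these components.

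By (2) and Proposition 2,
$$
\kappa=\sum_C2\deg\mathcal L|_C\le\sum_{C\subset\mathcal X_0}(2g_C-2+m_C)=\kappa .
$$
Equality must hold term by term. Every component of $\mathcal X_0$ is therefore abelian and satisfies $|\Sigma_C|=m_C$. If $\mathcal X_0$ had a node, there would thus be a toric fibre above it, contrary to Lemma 1(1). Hence $\mathcal X_0$ is smooth.

Let $C\simeq\mathbb P^1$ be a component above a point of $\mathcal X_0$ that lies on no cusp. It is abelian with $\Sigma_C=\emptyset$. The positive-slope part of each $H_\tau$ is horizontal, since $\deg\Omega_C^1<0$, so it vanishes by Proposition 1. Thus $\deg\omega|_C\le0$, and likewise for $A^\vee$. The determinant of the Hodge bundle is ample on the Siegel moduli scheme [FC, V.2], so the moduli map contracts $C$. This proves the assertion on $A$.

Finally, by Lemma 2 the stabilizer in $G/\{\pm1\}$ of a point $x\in\mathcal X_0(k)$ has order prime to $p$. In a suitable coordinate it acts on the completed local ring $R[\![z]\!]$ through a faithful character. The quotient is therefore smooth. If the stabilizer is non-trivial, $z=0$ is the only section through $x$ with a non-trivial stabilizer, and a cusp through $x$ must be this section. So the special points remain disjoint. ∎

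**Example 1.** Let $p\equiv1\pmod{12}$, and let $Y$ be the Shimura curve of discriminant $2p$ over $\mathbb Q$. It has genus $1+(p-1)/12$ and no elliptic points, so $n=p-1$. By the theorem of Čerednik and Drinfeld [BC], its reduction at $p=n+1$ is totally degenerate. The bound in Theorem 1 is therefore sharp.

The quotient of $X_0(p)$ by the Fricke involution has a modular embedding over $\mathbb Q(\sqrt p)$. For $p>71$ it has positive genus, $n=(p+1)/2$, and its Jacobian has toric reduction at $p$. So the factor $e_p$ is needed.

**Example 2.** Let $Y$ be a Teichmüller curve with quadratic trace field other than $\mathbb Q(\sqrt2)$ and $\mathbb Q(\sqrt5)$. Then $w=12$. A prime $p\ge5$ at which $Y$ does not have potentially good reduction is at most $6|\chi(Y)|+1$ if it is unramified, and at most $12|\chi(Y)|+2$ otherwise. The genus of the underlying translation surface plays no role.

## 2. Fields of moduli and Picard–Fuchs equations

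### 2.1. The cusps

Suppose that $Y$ has cusps, so that $M=F$, and that $p$ is unramified in $F$. The family $A$ defines a map $f$ from $X$ to a toroidal compactification $\overline{\mathcal M}$ of a Hilbert modular scheme of level $\ell$. We use the following facts from [Ra, Ch].

The scheme $\overline{\mathcal M}$ can be chosen smooth and projective over $W$, with boundary $\partial$ a relative divisor with simple normal crossings. Its logarithmic tangent bundle is $\bigoplus_\tau\mathcal Hom(\omega_\tau,\mathfrak t_\tau)$. Its completion along a connected component of $\partial$ is the quotient of a formal toric scheme by a freely acting group of units. The characters $q^\nu$ of the torus are indexed by a fractional ideal of $F$, and the fan subdivides the totally positive cone. On the toric charts, each $\omega_\tau$ is generated by an invariant differential $\omega_\tau^{\rm can}$ of the uniformizing torus.

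**Lemma 4.** *If $p$ is also large, then $f$ extends to $\mathcal X_0\to\overline{\mathcal M}$. At a cusp with local equation $z$,*
$$
f^*q^\nu\in z^{a(\nu)}R[\![z]\!]^\times,\qquad a(\nu)\in\mathbb Z. \tag{8}
$$

*Proof.* Away from the cusps this follows from Theorem 1. Choose $\mathcal X$ so that $f$ extends to it, and let $Z\subset\mathcal X$ be the fibre over the reduction of a cusp. By Lemma 1(2), $Z$ maps into $\partial$. Since $Z$ is a point or a tree of rational curves, the completion of $\mathcal X$ along $Z$ lifts to the formal toric scheme.

For totally positive $\nu$, the function $q^\nu$ is regular and vanishes exactly on the boundary. By the theorem on formal functions, $f^*q^\nu$ lies in $R[\![z]\!]$, and its divisor is supported on $z=0$. This proves (8) for such $\nu$, and hence for all $\nu$.

The linear form $a$ lies in a cone of the fan. The monomials regular on the corresponding chart pull back to $R[\![z]\!]$, so $f$ contracts $Z$. ∎

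### 2.2. Ramification

The *field of moduli* of $Y$ is the fixed field of those $s\in\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ for which some isomorphism $\overline Y^{\,s}\to\overline Y$ takes $P^s$ to $P$ for every special point $P$.

**Theorem 2.** *A large prime that is unramified in $F$ is unramified in the field of moduli of $Y$.*

*Proof.* If $Y$ is compact, consider the pair $(\mathcal X_0,\mathcal A)$ with its $\mathcal O_M$-action. Otherwise consider the triple $(\mathcal X_0,D,f)$. Conjugation by $s\in\operatorname{Gal}(K/W[1/p])$ produces a second lift to $R$ of the same special fibre. We show that the two lifts are isomorphic.

On the special fibre put $\mathcal T=\bigoplus_\tau\mathcal T_\tau$, where $\mathcal T_\tau=\mathcal Hom(\omega_\tau,\mathfrak t_\tau)$, and let $\Theta$ be the sheaf of vector fields vanishing on $D$. The Kodaira–Spencer map $\Theta\to\mathcal T_{\tau_1}$ is non-zero by (7). It is an isomorphism, since both sides have degree $-\kappa$.

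Every other $\mathcal T_\tau$ is zero or a line bundle of degree $-2\deg\omega_\sigma$, with $\sigma$ above some $\sigma_j$, $j\le r$. The map $\varphi_j$ is not constant, because $\rho_j(\Gamma)$ is not abelian. So this degree is negative.

Suppose that the two lifts are identified modulo $\pi^a$. Locally, the identification of the pointed curves extends modulo $\pi^{a+1}$, and the extensions form a torsor under $\Theta$. For each extension, the two families differ by a local section of $\mathcal T$. In the compact case this is the deformation theory of abelian schemes with endomorphisms. In the other case it holds because $\mathcal T$ is the pull-back of the logarithmic tangent bundle and both maps satisfy (8) with the same exponents.

Changing the extension changes this section through the Kodaira–Spencer map. There is thus a unique local extension for which the $\tau_1$-component vanishes, and these extensions glue. The remaining components become global sections of negative line bundles, so they vanish too.

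By induction and Grothendieck's existence theorem, we obtain an isomorphism of the two lifts that is the identity modulo $\pi$. It commutes with the action of $G$ on the curves, since an automorphism of a stable pointed curve is determined by its reduction. It therefore induces an isomorphism $\overline Y^{\,s}\to\overline Y$. This takes $P^s$ to $P$, because special points have distinct reductions. Hence every inertia group above $p$ fixes the field of moduli. ∎

### 2.3. The set $S$

Let $Y$ be affine of genus zero. Let $t$ be a Hauptmodul that vanishes at a cusp and takes the values $1$ and $\infty$ at two other special points. Let $t_1,\dots,t_h$ be its finite values at the special points.

The bundle $\omega_{\sigma_j}^{\otimes w}$ descends to $\overline Y$. Let $s_j$ be a section of it with divisor supported at $t=\infty$. The periods of $s_j^{1/w}$ satisfy a Picard–Fuchs equation $L_j$ having $0$ as an exponent at every finite point, which is the normalization of [Bo, Lemma 1]. Let $y_j=1+O(t)$ be its holomorphic solution at $t=0$.

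The family $A$ is defined over a number field [MV, Corollary 6.2]. So the $t_i$ and the coefficients of $y_1,\dots,y_g$ generate a number field $K_Y$.

**Corollary 1.** *Let $S$ consist of the primes that are at most $n+1$ or divide $w\cdot\operatorname{disc}F$. Then $K_Y$ is unramified outside $S$, the non-zero differences $t_i-t_{i'}$ are units of $\mathcal O_{K_Y}[S^{-1}]$, and $y_1,\dots,y_g\in\mathcal O_{K_Y}[S^{-1}][\![t]\!]$.*

*Proof.* Let $p\notin S$. By Theorem 1, $t$ identifies $\mathcal X_0/G$ with $\mathbb P^1_R$, and the differences are units.

Scale $s_j$ so that it is integral on $\mathcal X_0$ and non-zero on the special fibre. Its divisor then lies over $t=\infty$, so $s_j/(\omega_j^{\rm can})^w$ is a unit of $R[\![z]\!]$ at a cusp above $t=0$. The periods of $\omega_j^{\rm can}$ over vanishing cycles are constant. Hence $y_j^w$ is this unit divided by its constant term.

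Since $t$ is a unit times a power of $z$, we get $y_j^w\in1+tR[\![t]\!]$. As $p\nmid w$, the same holds for $y_j$. Finally, the isomorphisms in the proof of Theorem 2 respect $f$ and $t$. The inertia groups above $p$ therefore fix the $t_i$ and the $y_j$. ∎

## 3. The remaining primes and heights

In this section $Y$ has cusps, $p$ is any prime, and $\ell\in\{3,5\}$. The letter $c$ denotes positive constants that depend only on $F$. Thus $m\le c$ and $\kappa\le cn$. We normalize the valuation by $v(p)=1$. The *thickness* of a node $xy=\pi^a$ is $v(\pi^a)$.

### 3.1. Functions on the dual graph

The scheme $\overline{\mathcal M}$ has a projective model over $\mathcal O_{F'}[1/\ell]$, where $F'$ is the Galois closure of $F(\mu_\ell)$ [Ra, Ch, DP]. The description of the boundary in Section 2.1 remains valid at the ramified primes. Only finitely many such schemes occur for a given $F$.

The de Rham bundle is locally free of rank two over $\mathcal O_F\otimes\mathcal O_{\overline{\mathcal M}}$. Its quotient $\mathcal E$ through $\sigma_1$ is a bundle of rank two with a connection. The Hodge bundle defines a line subbundle $\mathcal L\subset\mathcal E$ outside a closed set that lies over the ramified primes and misses the boundary. We blow up over this set so that $\mathcal L$ extends as a subbundle. On the toric charts, $\mathcal E$ has a basis $\omega^{\rm can},\eta$ such that
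$$
\mathcal L=\langle\omega^{\rm can}\rangle,\qquad\nabla\eta=0,\qquad\nabla\omega^{\rm can}=\theta\otimes\eta, \tag{9}
$$
where $\theta$ is a combination of the $d\log q^\nu$ with constant integral coefficients [K2, §§1–2]. Put $\mathcal P=\mathcal Hom(\mathcal E/\mathcal L,\mathcal L)$.

Fix an ample line bundle $\mathcal H$ on $\overline{\mathcal M}$. In characteristic zero, $\det\omega$ is ample on the minimal compactification. So for some $a$, the bundle $(\det\omega)^a\otimes\mathcal H^{-1}$ has no base point off the boundary. By (1), $\deg f^*\mathcal H\le cn$.

Let $\mathcal X_1$ be the stable reduction of the pointed map $f$. For a component $C$ of it, let $m_C$ count the cusps and the branches of nodes on $C$, and put
$$
\kappa_C=2g_C-2+m_C,\qquad d_C=\deg f^*\mathcal P|_C .
$$
Components with $\kappa_C\le0$ are not contracted by $f$, and $\sum\kappa_C=\kappa$. Hence $\sum|\kappa_C|$ and the numbers of components and nodes are at most $cn$. For $\mathcal P$, and for the line bundle of each boundary component $\partial_i$, the absolute values of the degrees on the components also add up to at most $cn$, because $\mathcal H$ is ample.

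Let $\mathcal G$ be the dual graph of $\mathcal X_1$, with thicknesses as edge lengths, embedded in the Berkovich analytification of $X$. Remove from it the unmarked rational trees attached at a single node, and call the result $\mathcal G'$. It contains the dual graph $\mathcal G_0$ of $\mathcal X_0$.

We use the *slope formula* [KRZ, §2]. Let $s$ be a rational section of a line bundle $\mathcal N$ on $\mathcal X_1$, without zeros or poles on $U$. Then $v(s)$ is linear with integral slope on each edge. The outgoing slopes at $C$ add up to $\deg\mathcal N|_C$ minus the orders of $s$ at the cusps on $C$. Summing over the vertices above a given level shows that every slope is bounded by the sum of the absolute values of these quantities.

We apply this to the equations of the $\partial_i$, obtaining functions $h_i\ge0$. Their sum $h$ is positive exactly where the reduction is toric. We also apply it to the Kodaira–Spencer map $f^*\mathcal P\to\omega_{\mathcal X_1/R}(D)$, which is an isomorphism on $X$. Its valuation $\delta\ge0$ satisfies
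$$
\sum(\text{outgoing slopes of }\delta\text{ at }C)=\kappa_C-d_C. \tag{10}
$$
Choose an integer $N$ with $2\le N\le cn$ that bounds the numbers of vertices and edges, the sum $\sum|d_C|$, and all slopes of $\delta$, $h$ and the $h_i$.

**Lemma 5.** *Let $a$ be the least even integer with $2^{a/2}>N$. On $\mathcal G'$ we have $\delta\le\delta_0:=a(N^2+N+1)$.*

*Proof.* Suppose that $\delta(C_0)>\delta_0$ at a vertex of $\mathcal G'$. Some open subinterval of $(a,\delta_0)$ of length $aN$ contains no value of $\delta$ at a vertex. Take the union of the components whose values lie above this interval, and let $Z$ be its connected component containing $C_0$. On each edge leaving $Z$, the function $\delta$ drops by at least $aN$, so the edge has length at least $a$.

Since $Z$ meets $\mathcal G'$, we have $\sum_{C\subset Z}\kappa_C\ge0$. The inequality is strict if no edge leaves $Z$. Summing (10) over $Z$ therefore gives
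$$
0<\deg f^*\mathcal P|_Z\le N. \tag{11}
$$

Modulo $p^a$, each node at which $Z$ meets another component has equation $xy=0$. So $Z$ lifts to a closed subscheme $\mathcal Z\subset\mathcal X_1\otimes R/p^a$ that is a flat proper nodal curve, and these nodes become smooth sections of it. The Kodaira–Spencer map vanishes at the generic points of $\mathcal Z$, and hence on all of $\mathcal Z$. Thus $\mathcal L$ is horizontal on $\mathcal Z$, and $\mathcal P$ inherits a connection. It has values in the dualizing sheaf, with simple poles along these sections and the cusps.

Along each such section the residue on $\mathcal E$ has square zero. It vanishes if the section maps to the interior, and is strictly triangular by (9) otherwise. The residues on $\mathcal L$ and $\mathcal E/\mathcal L$ are therefore divisible by $p^{a/2}$. The residue theorem gives $\deg f^*\mathcal P|_Z\equiv0\pmod{p^{a/2}}$, which contradicts (11). ∎

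**Proposition 3.** *For every $p$, the thicknesses of the nodes of $\mathcal X_0$ add up to at most $c\,n^{g+3}\log(n+1)$.*

*Proof.* We first bound $h$ at the components of $\mathcal X_0$. Let $C$ be a toric vertex of $\mathcal G'$. The removed trees attached to $C$ are toric by Lemma 1(2), and $\mathcal P$ has degree zero on toric components. Sum (10) over $C$ and these trees. We find that the outgoing slopes of $\delta$ at $C$ within $\mathcal G'$ have non-negative sum, and positive sum if $C$ is a component of $\mathcal X_0$.

Starting at a toric component of $\mathcal X_0$, we can therefore follow edges of $\mathcal G'$ on which $\delta$ has slope at least one, until we reach an abelian component. By Lemma 5 this path has length at most $\delta_0$. Hence $h\le N\delta_0$ at every component of $\mathcal X_0$.

Next consider an edge of $\mathcal G$ that lies in $\mathcal G_0$ and on which $h=0$. Its node maps to the interior, so there the Kodaira–Spencer map is given by a Kähler differential
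$$
u_1\,dx+u_2\,dy=(u_1x-u_2y)\,dx/x .
$$
At the midpoint, $\delta$ is thus at least half the length of the edge. The length is therefore at most $2\delta_0$.

The rest of the open edges of $\mathcal G_0$ consists, up to vertices, of at most $N$ maximal open intervals on which $h>0$. Let $I$ be one of them, of length $\mu$. At its endpoints $h\le N\delta_0$. By Lemma 1(2), the whole annulus over $I$ reduces into the boundary. This annulus is contractible, so it lifts to the torus, and the $q^\nu$ are units on it. Along $I$ we therefore have
$$
v(q^\nu)=\operatorname{Tr}\bigl(\nu(\alpha+s\beta)\bigr),\qquad 0<s<\mu .
$$
Here $\alpha\in F\otimes\mathbb R$, the element $\beta$ lies in one of finitely many fractional ideals, and $\alpha+s\beta$ is totally positive.

If $\beta=0$, each $q^\nu$ has a dominant constant term on the annulus. Then $d\log q^\nu$ has valuation at least $\mu/2$ at the midpoint, and (9) gives $\mu\le2\delta_0$.

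If $\beta\ne0$, orient $I$ so that $\sigma_j(\beta)<0$ for some $j$. For small $s$, the point $\alpha+s\beta$ lies in a single cone of the fan. After multiplication by a unit, this is one of finitely many cones. The coordinates of the point in that cone are among the $h_i$. So all conjugates of $\alpha$ are bounded by $cN\delta_0$, and all conjugates of $\beta$ by $cN$.

The norm of $\beta$ has absolute value at least $1/c$, whence $|\sigma_j(\beta)|\ge N^{1-g}/c$. The positivity of $\sigma_j(\alpha+s\beta)$ now gives $\mu\le cN^g\delta_0$. The total length of $\mathcal G_0$ is thus at most $cN^{g+1}\delta_0$, as required. ∎

### 3.2. Heights in genus zero

**Theorem 3.** *Let $Y$ be an affine Kobayashi geodesic of genus zero with a modular embedding over $F$. The cross-ratio of any four cusps has absolute logarithmic Weil height at most $c\,n^{g+5}$.*

*Proof.* Let $t$ be the Hauptmodul with values $0,1,\infty,u$ at the four cusps. On $U$ it is a unit of degree $m$. The slope formula on $\mathcal X_0$ bounds the slopes of $v(t)$ by $2m$. Comparing a cusp above $1$ with a cusp above $u$, we obtain from Proposition 3
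$$
|v(u)|\le c\,n^{g+3}\log(n+1)
$$
at every finite place. By Theorem 1, $v(u)=0$ unless $p\le cn$. Since $\sum_{p\le cn}\log p\le cn$, the finite places contribute at most $c\,n^{g+5}$ to the height.

For the archimedean places, recall from Section 1.1 that every conjugate of $U$ is again uniformized by a lattice with a modular embedding over $F$. Let $a\in\mathcal O_F$ be the trace of a hyperbolic element of such a lattice. By the Schwarz–Pick lemma, no conjugate of $a$ exceeds $a$ in absolute value. Only finitely many such traces have absolute value at most $3$. Closed geodesics on the conjugates of $U$, and hence on those of $Y$, therefore have length at least $1/c$.

Suppose that $|u|>1$ at some archimedean place. There are at most $cn$ special points, so the region $1<|t|<|u|$ contains a round annulus without special points, of modulus at least $\log|u|/(cn)$. Its core separates two of the cusps from the other two. The corresponding closed geodesic has length at most $cn/\log|u|$. Hence $\log|u|\le cn$, which completes the proof. ∎
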